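\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The fractal Weyl exponent in any dimension]
{The Fractal Weyl Exponent for Generic Negatively Curved Manifolds of Any Dimension}
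\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the resonances in a strip for a negatively curved manifold with asymptotically hyperbolic ends. The fractal Weyl law predicts the order of growth $(1+\dim K)/2$, where $K$ is the trapped set. We prove this prediction for generic metrics in every dimension, with no conformality, pinching or pressure assumption. We express the exponent through entropy and Lyapunov exponents, and as a by-product we compute the dimension of the generic trapped set. We end with a three-dimensional example in which the exponent jumps under arbitrarily small perturbations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Manifolds and trapped sets}
Let $(X,g_0)$ be an even asymptotically hyperbolic manifold of dimension $n+1\geq2$. Thus $X$ is the interior of a compact manifold with boundary, and $g_0=(d\mathsf x^2+g_1(\mathsf x^2))/\mathsf x^2$ near the boundary $\{\mathsf x=0\}$. We assume that the sectional curvature is negative and that $\pi_1(X)$ is neither trivial nor cyclic. The basic examples are the non-elementary convex co-compact hyperbolic manifolds of infinite volume.

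Fix $\Omega=\{\mathsf x\geq\mathsf x_0\}$, with $\mathsf x_0$ so small that the level sets with $\mathsf x\leq\mathsf x_0$ are strictly convex. Let $\cG$ be the set of smooth negatively curved metrics equal to $g_0$ outside $\Omega$. With the $C^\infty$ topology it is a Baire space. The \emph{trapped set} $K\subset SX$ of $g\in\cG$ is the union of the bounded orbits of the geodesic flow. We write $\dim K$ for its upper Minkowski dimension.

An ergodic probability measure $\mu$ on $K$ has an entropy $h(\mu)$ and positive Lyapunov exponents $\chi_1\leq\dots\leq\chi_n$. Put
$$
\chi[d]=\chi_1+\dots+\chi_m+(d-m)\chi_{m+1},\qquad m\leq d\leq m+1\leq n .
$$
By Ruelle's inequality, $h(\mu)\leq\chi[n]$. The \emph{Lyapunov dimension} $d(\mu)$, the \emph{escape rate} $\gamma(\mu)$ and the number $\delta(g)>0$ are defined by
$$
\chi[d(\mu)]=h(\mu),\qquad \gamma(\mu)=\chi[n]-h(\mu),\qquad \delta(g)=\sup_\mu d(\mu).
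$$

\subsection{Resonances}
Let $\Delta_g\geq0$ be the Laplacian. The resolvent $R_g(\lambda)=(\Delta_g-n^2/4-\lambda^2)^{-1}$ continues meromorphically from $\Im\lambda>0$ to $\C$ as a map $L^2_{\rm comp}\to L^2_{\rm loc}$. Its poles are the \emph{resonances}, and the multiplicity of a non-zero resonance is the rank of the residue. Counting with multiplicities, we put
$$
N_g(T,\sigma)=\#\{\text{resonances }\lambda:\ 1<\Re\lambda<T,\ \Im\lambda>-\sigma\},
$$
$$
\nu_g(\sigma)=\limsup_{T\to\infty}\frac{\log N_g(T,\sigma)}{\log T}.
$$
Datchev and Dyatlov \cite[Theorem~2]{DD} proved that a disc of fixed radius centred at $T$ contains $O(T^\nu)$ resonances whenever $2\nu+1>\dim K$. Hence
\begin{equation}\label{upper}
\nu_g(\sigma)\leq(1+\dim K)/2\qquad\text{for all $g\in\cG$ and $\sigma>0$.}
\end{equation}
The fractal Weyl conjecture \cite{LSZ,Zw} asserts that this bound is attained in wide strips.

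\subsection{Main result}

\begin{theorem}\label{th1}
For all $g$ in a dense $G_\delta$ subset of $\cG$ and all sufficiently large $\sigma$,
$$
\nu_g(\sigma)=\frac{1+\dim K}{2}=1+\delta(g).
$$
If the curvature of $g$ is at least $-a^2$, one may take any $\sigma>na/2$.
\end{theorem}

The lower bound is a consequence of a more precise statement.

\begin{theorem}\label{th2}
For all $g$ in a dense $G_\delta$ subset of $\cG$, and every ergodic measure $\mu$ on $K$ of positive entropy,
$$
\nu_g(\sigma)\geq1+d(\mu)\qquad\text{for all }\sigma>\gamma(\mu)/2 .
$$
\end{theorem}

These theorems concern the order of growth for generic metrics. They give neither an asymptotic formula nor a bound for all large $T$, and they do not decide the conjecture for a given metric, such as one of constant curvature.

\subsection{Discussion}
Davies and Pushnitski \cite{DP} showed that a quantum graph has as many resonances as its geometry allows, unless a degeneracy causes a cancellation in a determinant. They hoped that this would throw light on higher dimensions. Theorem~\ref{th1} says that the corresponding cancellations for chaotic scattering on manifolds are exceptional.

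Fractal upper bounds go back to Sj\"ostrand \cite{Sj}; see \cite{GLZ,SZ,NSZ,DD}, and \cite{Cu,So} for recent improvements in narrow strips. The published lower bounds for hyperbolic manifolds \cite{GZ,GN,JN} come from trace formulae and are far from \eqref{upper}. Sharp counts are known for a Walsh model of an open quantum map \cite{NZ}, and in some cases where $K$ is a smooth manifold; see the introduction of \cite{DD}.

For surfaces the identity $\dim K=1+2\delta(g)$ always holds. Our main concern is the case $n\geq2$. There the flow expands different directions at different rates, there is no single Ehrenfest time, and the identity can fail. We obtain it for generic metrics by counting resonances.

The proof compares two estimates of the approximate rank of the wave propagator at frequency $T$ and at a time which is a large multiple of $\log T$. If all metrics near a given one have few resonances, this rank is small (Theorem~\ref{lowrank}). For a suitable random perturbation it is large. To show this we isolate the geodesics that resemble $\mu$ by means of a rapidly oscillating perturbation, and then estimate a Schatten norm (Theorem~\ref{schatten}). Section~\ref{sec.dyn} contains the dynamical preparation and Section~\ref{sec.main} the main argument. The two theorems just named are proved in Sections~\ref{sec.det} and~\ref{sec.sch}.

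Several ideas are borrowed. Plurisubharmonicity was used for generic resonance counting in \cite{CH}, and the symmetry of the resolvent was combined with small multiplicative perturbations in \cite{Sj2}. Principal minors of maximal modulus are a tool of numerical linear algebra \cite{MP}. Random translations and singular value functions come from Falconer \cite{Fa}, and Lemma~\ref{dimension} is a two-sided form of a covering argument of Feng and Simon \cite{FS}. Section~\ref{sec.sch} adapts the use of the two-point motion and of negative Sobolev norms for random maps \cite{DKK,DeD}. The second order effect of a fast oscillation is Kapitza's effective potential.

\subsection{Example}
In Section~\ref{sec.ex} we describe three-manifolds, depending on $a\in(0,1)$, whose trapped set is smooth and for which $\nu_g\leq2$. For generic nearby metrics the exponent is at least $3-a$, up to an arbitrarily small error.

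\section{The trapped set}\label{sec.dyn}

\subsection{Notation}
We fix $g\in\cG$ and denote its geodesic flow by $\Phi^t$. Geodesics are lifted to the universal cover without change of notation, and $o$ is a base point there. Let $Y$ be a domain of the same form as $\Omega$ and slightly smaller, so that it is still convex and $K$ lies over its interior.

For a geodesic segment $c$, let $\ell(c)$ be its length. Let $J(c)$ be the volume density at one end, in polar coordinates centred at the other. For $\ell(c)\geq1$ we have $\log J(c)=\int_c\mathsf u+O(1)$, where $\mathsf u$ is the rate of growth of unstable volume. We use freely that the distance between two geodesics is convex, that two segments with nearby ends are exponentially closer in the middle, and that entropy is upper semicontinuous on $K$. We write $s_1\geq s_2\geq\cdots$ for singular values and $\|\cdot\|_p$ for Schatten norms.

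\subsection{An upper bound for the dimension}

\begin{lemma}\label{dimension}
For every $g\in\cG$ one has $\dim K\leq1+2\delta(g)$.
\end{lemma}

\begin{proof}
1. We may assume that $\delta(g)<n$. Let $\delta(g)<d<n$, $m=\lfloor d\rfloor$ and $f=\Phi^L$. Let $s_i$ be the singular values of $df$ on the stable bundle, and put $\psi=s_1\cdots s_ms_{m+1}^{d-m}$. There is $c>0$ such that $h(\mu)-\chi[d]\leq-3c$ for all ergodic $\mu$. By the subadditive variational principle \cite{CFH,BCH}, the supremum of this expression is the limit of $L^{-1}P(f,\log\psi)$, where $P$ is the topological pressure. Fix a large $L$ and then a small $\eps$. For each $a\geq1$ we can then cover $K$ by Bowen balls for $f$, of length $a$ and radius $\eps$, on which the suprema of $\prod_{j<a}\psi\circ f^j$ add up to $O(e^{-cLa})$.

2. Let $r$ be small. For $v\in K$ let $a$ be the least integer with $\prod_{j=1}^as_{m+1}(f^{-j}v)\leq r$, and define $b$ in the same way for $-v$. Sort the points $v$ into classes according to $a$, $b$ and the Bowen balls containing $f^{-a}v$ and $f^{-b}(-v)$. We subdivide a class, working from both ends towards time $0$. Distances are measured modulo small time shifts, and the $s_i$ are evaluated along one member of the class.

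Suppose that a part has diameter at most $w_-$ at time $-iL$ and at most $w_+$ at time $jL$, with $w_+\leq w_-$. By the local product structure, differences of its points at time $-iL$ have unstable components $O(e^{-c'(i+j)L}w_-)$. If $i+j$ exceeds a suitable constant, then at time $-(i-1)L$ the part lies within $s_{m+1}w_-$ of an ellipsoid with semi-axes $Cs_1w_-,\dots,Cs_nw_-$. It therefore splits into at most
$$
Cs_1\cdots s_m/s_{m+1}^m=C\psi/s_{m+1}^d
$$
parts of diameter $s_{m+1}w_-$, where $C$ does not depend on $L$. If $w_+>w_-$, we make the corresponding step at the other end.

3. The numbers $w_\pm$ stay comparable, so both are $O(r)$ when the process stops. Each part is then covered at time $0$ by $O(1/r)$ balls of radius $r$. In all we have used $O(r^{-1-2d})(\sum_aC^ae^{-cLa})^2$ balls, and the series converges if $L$ is large.
\end{proof}

\subsection{A horseshoe with a gate}
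From now on $\mu$ is a fixed ergodic measure with $h=h(\mu)>0$, and $\chi=\chi[n]$, $\gamma=\chi-h$. Constants in $O(\eps)$ and $C\eps$ do not depend on $\eps$.

\begin{lemma}\label{horseshoe}
For small $\eps>0$ there are $L_0>0$ and a set $\cA\subset\pi_1(X)$ of $e^{(h+O(\eps))L_0}$ ``letters'' with the following properties.
\begin{enumerate}[\rm (i)]
\item For each bi-infinite string $(a_i)$, with partial products $\beta_i=\beta_{i-1}a_i$, the points $\beta_io$ follow a geodesic at bounded distance. Each letter accounts for a length $(1+O(\eps))L_0$. Distinct finite strings of the same length have distinct products, and their geodesics separate to a fixed distance, whether they are lifted to start together or to end together. Let $\Lambda\subset K$ be the compact set formed by all these geodesics.
\item Along a segment of length $r$ in $\Lambda$, the linearised Poincar\'e map has singular values $e^{(\pm\chi_i+O(\eps))r+O(1)}$, and $J=e^{(\chi+O(\eps))r+O(1)}$. This remains true for nearby segments and $C^2$-close metrics.
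\item There are an open set $U\subset Y$ of small diameter, with coordinates $(x_0,x')\in\R\times\R^n$, and a function $0\leq b\in C_c^\infty(Y)$ such that the following holds. Every geodesic of $\Lambda$ meets $U$, and $b$ vanishes near the projection of $\Lambda$. Every segment $c$ with $\ell(c)\geq1$ which passes through $U$ with $|\dot x'|>|\dot x_0|/4$ satisfies $\int_cb\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Properties (i) and (ii) come from Katok's construction \cite{Ka,ACW}, which we recall. Take $\eps$-tempered Lyapunov norms for $\mu$. Take a compact set $Z$ of positive measure and very small diameter, on which these norms and the Oseledets splitting are almost constant. By Katok's entropy formula and recurrence, for some large $L_1$ there are $e^{(h+O(\eps))L_1}$ separated orbit segments of length $L_1$ from $Z$ to $Z$. They define distinct elements of $\pi_1(X)$.

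Every concatenation is shadowed by a geodesic, with error $O(e^{-cu}\operatorname{diam}Z)$ at time $u$ from the nearest junction. Together with convexity this gives (i). The distortion of the Lyapunov norm at that time is $O(e^{\eps u})$. So in these norms the derivative over each unit of time is arbitrarily close to a block diagonal map, whose blocks expand by $e^{\pm\chi_i+O(\eps)}$. Invariant cones give (ii).

2. Let $q$ be large. Consider the words of $q$ letters whose first and last $\lceil\sqrt q\rceil$ letters equal one fixed letter. In any concatenation of such words, the geodesic along a word is determined by that word up to $O(e^{-c\sqrt q})$. At each junction it follows a fixed arc to the same accuracy.

Take Fermi coordinates along a short piece of this arc. Put $N=q^2$ and $r_0=N^{-2}$, and divide the shell $r_0\leq|x'|\leq2r_0$ into $N\times N$ equal cells according to $x_0$ and $|x'|$. Along a geodesic strand in the tube $|x'|\leq 2r_0$, the function $|x'|$ is convex. Either $x_0$ is monotone, or the strand has length $O(r_0)$. Hence a strand meets $O(N)$ cells, and a word meets $O(qN)=o(N^2)$ cells.

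So some interior cell is avoided, together with its neighbours, by half of the words. We take these words as our letters; (i) and (ii) persist. Let $b$ be very large on the cell and supported close to it. Let $U$ be the part of $\{|x'|<r_0\}$ over the middle third of the $x_0$-range of the cell. As $r_0\ll1/N$, a geodesic through $U$ with $|\dot x'|>|\dot x_0|/4$ crosses the cell in both directions of time.
\end{proof}

The gate $U$ allows us to recognise $\Lambda$. For $\phi\in C_c^\infty(U;\R)$ and $\psi=x_0+e\cdot x'$, where $|e|\leq1$, consider the even function
\begin{equation}\label{fi}
f(x,v)=\phi(x)^2\,|d\psi|^2/d\psi(v)^2,\qquad |v'|\leq|v_0|/3,
\end{equation}
extended continuously to the other directions.

\begin{lemma}\label{select}
Given $C'$, there are functions $f_1,\dots,f_m$ of the form \eqref{fi} and bounded open sets $\cO''\Subset\cO'\Subset\cO\subset\R^m$ such that, for large $t$ and with $f=(f_i)$:
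\begin{enumerate}[\rm (i)]
\item if $c$ is a segment in $\Lambda$ and $|\ell(c)-t|\leq C'\eps t$, then $t^{-1}\int_cf\in\cO''$;
\item for $x,y\in Y$, the sum of $J(c)^{-1}$ over the geodesics from $y$ to $x$ with $1\leq\ell(c)\leq2t$, $\int_cb\leq3$ and $t^{-1}\int_cf\in\cO$ is at most $e^{(-\gamma+C\eps)t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiation of $(v_0+e\cdot v')^{-2}$ in $e$ produces $v_0^{-2}$ times every monomial in $v'/v_0$. So there is a sequence $f_i$ which separates the even measures on $\{x\in U,\ |v'|\leq|v_0|/4\}$. Let $M_\Lambda$ be the set of invariant measures on $\Lambda$ whose mass is within $C'\eps$ of $1$. Let $\cO_m$ be the $1/m$-neighbourhood of its image under integration of $f_1,\dots,f_m$. Let $M_m$ be the compact convex set of invariant measures on $K$ of mass at most $2$ which annihilate $b$ and have image in $\overline{\cO_m}$.

Let $\nu$ be a limit of measures $\nu_m\in M_m$. By Lemma~\ref{horseshoe}(iii), its even part agrees over $U$ with that of some $\nu'\in M_\Lambda$. By invariance they agree on all orbits meeting $U$, and these orbits carry $\nu'$. Thus the even part of $\nu$ dominates that of $\nu'$.

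The functional $h(\nu)-\int\mathsf u\,d\nu$, extended homogeneously, is additive, non-positive, upper semicontinuous and invariant under $v\mapsto-v$. It is at most $-\gamma+C\eps$ on $M_\Lambda$, and therefore, with a larger $C$, on $M_m$ for large $m$. Take $\cO=\cO_m$, and let $\cO',\cO''$ be smaller neighbourhoods of the image of $M_\Lambda$. Then (i) follows by compactness.

In (ii), the geodesics with length in a given unit interval form a separated set, up to bounded multiplicity. Misiurewicz's proof of the variational principle \cite[Theorem~9.10]{Wa} bounds the growth rate of the sum by the value of our functional at a limit of weighted averages of the measures $t^{-1}\int_c$. Any such limit lies in $M_m$.
\end{proof}

\subsection{Encounters}
A geodesic $c$ has a \emph{$\rho$-encounter} at times $u\leq u'$ if $\dot c(u')$ is within $\rho$ of $\pm\alpha\dot c(u)$ for some deck transformation $\alpha\neq1$.

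\begin{lemma}\label{encounter}
There is $c_1>0$, independent of $\eps$, with the following property. Let $e^{-t}\leq\rho\leq t^{-10}$, and choose a string of $O(t)$ letters uniformly at random. With probability $1-O(t^4\rho^{c_1h/2})$, no geodesic following the string at bounded distance has a $\rho$-encounter at times further than $c_1\log(1/\rho)$ from its ends. Geodesics of metrics $C^3$-close to $g$ are allowed.
\end{lemma}

\begin{proof}
Choose $c_1$ so that the two strands stay $O(\rho^{1/2})$-close for the time $w=c_1\log(1/\rho)$. Let $\beta_io$ be near $c(u')$, and condition on the first $i$ letters. There are $O(t)$ possibilities for $\alpha$. If the sign is minus, $c(u'+w)$ is near $\alpha c(u-w)$. If it is plus, then $u'-u$ is bounded below, and by iteration $c(u'+w)$ is near $\alpha^jc(u'')$ for some $j=O(t)$ and $u''\in[u,u']$. In both cases there are $O(t^3)$ possibilities for the product of the letters accounting for the next length $w$. These letters form at least $ce^{hw/2}$ strings, with distinct products. It remains to sum over $i$.
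\end{proof}

\section{Proof of Theorems~\ref{th1} and \ref{th2}}\label{sec.main}

\subsection{Reduction to one frequency scale}

\begin{theorem}\label{dense}
Let $g\in\cG$, let $\mu$ be ergodic, and let $0<d<d(\mu)$, $\sigma>\gamma(\mu)/2$ and $l\geq5$. For large $T$ there are metrics $g_T\in\cG$, converging to $g$ in $C^l$, with $N_{g_T}(3T,\sigma)\geq T^{1+d}$.
\end{theorem}

Let us deduce the main results. Away from the poles, the cut-off resolvent depends continuously on $g$, and the rank of a contour integral is lower semicontinuous. Hence the sets
$$
\{g\in\cG:\ N_g(T,\sigma)>T^{1+d}\text{ for some }T>j\},\qquad d,\sigma,j\in\mathbb Q_+,
$$
are open, and their boundaries are nowhere dense. Let $g$ lie on none of these boundaries. If $d<d(\mu)$ and $\sigma>\gamma(\mu)/2$ for a measure $\mu$ of $g$, then by Theorem~\ref{dense} the metric $g$ lies in the closure of the above set, and so in the set itself, for every $j$. This proves Theorem~\ref{th2}. If the curvature is at least $-a^2$, then $\gamma(\mu)\leq na$. For $\sigma>na/2$, Theorem~\ref{th2}, \eqref{upper} and Lemma~\ref{dimension} now give
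$$
1+\delta(g)\leq\nu_g(\sigma)\leq(1+\dim K)/2\leq1+\delta(g),
$$
which is Theorem~\ref{th1}.

The rest of this section is the proof of Theorem~\ref{dense}. We may assume that $d\notin\Z$, and we fix $\sigma'\in(\gamma/2,\sigma)$.

\subsection{Few resonances imply low rank}
We call $g'=(1+q)g$ \emph{admissible} if $\supp q\subset\Omega$, $\|q\|_{C^l}=o(1)$, and $\|q\|_{C^j}=O(T^j)$ for all $j$. The following result is proved in Section~\ref{sec.det}.

\begin{theorem}\label{lowrank}
There is $C_0=C_0(n,l)$ such that the following holds for fixed $R$ and large $T$. With each admissible $g'$ one can associate a random metric $g''\in\cG$, $\|g''-g'\|_{C^l}\leq1/T$, with this property. Let $\tau\in[T,2T]$, and let $\mathsf n(\tau)$ be the mean number of resonances of $g''$ with $|\Re\lambda-\tau|\leq R+\sigma+1$ and $\Im\lambda>-\sigma$. Let $\cJ(\lambda)$ be a holomorphic family of operators from a Hilbert space to $L^2(Y)$, of norm at most $T^3$ for $|\lambda-\tau|\leq2(R+\sigma+2)$. Then, on a closed subspace of codimension at most $(1+\mathsf n(\tau))\log^4T$, the family $1_YR_{g'}(\lambda)\cJ(\lambda)$ is holomorphic and bounded by $T^{C_0}$ in the rectangle
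$$
|\Re\lambda-\tau|\leq R,\qquad-\sigma'\leq\Im\lambda\leq R .
$$
\end{theorem}

\subsection{Test geodesics and perturbations}\label{sec.pert}
We choose, in this order, a small $\kappa>0$, a large integer $k$, and $\eps>0$ with $\eps k$ small. We then let $T\to\infty$ and put
$$
B=T^\kappa,\qquad L=\log B,\qquad t=kL,\qquad\eta=B^{-\eps}.
$$
The constants in $T^C$, $B^C$, $B^{-c}$, $\eta^{-C}$ and $e^{C\eps t}$ do not depend on $\kappa$, $k$ or $\eps$; multiplicative constants and powers of $t$ may. Thus $e^{C\eps t}=B^{C\eps k}$ is an arbitrarily small power of $B$.

Cut a random string into blocks of $\lfloor L/L_0\rfloor$ letters, and number $k+1$ consecutive junctions by $0,\dots,k$. The letters within a length $C\eps L$ of a junction form its \emph{marker}. Here $C$ is so large that a block and the two adjacent markers determine the geodesic along the block up to $\eta^3$. For each marker take a corresponding geodesic, an arc of it of fixed length near the junction and away from $U$, and a uniformly distributed point $o_j$ on that arc.

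By Lemma~\ref{encounter}, applied to a longer string, there is no $\eta^{1/2}$-encounter with probability $1-o(1)$. In that case each of the $O(t)$ other strands comes within $10\eta$ of only a portion $O(\eta^{1/2})$ of the arc. We can therefore fix the markers and the points $o_j$ so that, for half of the strings, the geodesic meets each ball $B(o_j,10\eta)$ only in the obvious passage. Let $\cW_j$ be the set of $j$th blocks occurring in these strings. Then
\begin{equation}\label{count}
|\cW_j|=e^{(h+O(\eps))L},
\end{equation}
and \emph{every} string in $\cW_1\times\dots\times\cW_k$ has the same avoidance property for the balls $B(o_j,9\eta)$.

Take normal coordinates $(x_0,x')$ at $o_j$, with $x_0$ along the arc, and put $\Sigma_j=\{x_0=0,\ |x'|\leq2\eta^2\}$. A \emph{test geodesic} is a geodesic from $\Sigma_0$ to $\Sigma_k$ which follows a string in $\cW_1\times\dots\times\cW_k$. Its length is $(1+O(\eps))t$. We apply Lemma~\ref{select} with a corresponding $C'$.

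We use the metrics $g'=(1+q^\vartheta+q^\theta+q^\zeta)g$, defined as follows.

(a) The term $q^\vartheta$ is a sum of \emph{kicks} $\eta^{l+1}V_{\vartheta_j}(x/\eta)$, $1\leq j<k$, written in the coordinates at $o_j$. Here $V_{\vartheta_j}$ is a fixed cut-off times a polynomial of degree four, whose coefficients $\vartheta_j$ are uniformly distributed in $[-1,1]$. The cut-off is non-negative and supported in $\{1\leq x_0\leq2,\ |x'|\leq1\}$. Near $x'=0$ it is a non-zero function of $x_0$ alone.

(b) Let $p_\nu\geq0$ be a partition of unity on $Y$ by $O(B^{n+1})$ functions, with supports of diameter at most $1/B$ and $C^j$ norms $O(B^j)$. Put
$$
q^\theta=T^{-1}B^{n+3}\sum_\nu\theta_\nu p_\nu ,
$$
where the $\theta_\nu$ have a fixed density in $C_c^\infty(-1,1)$.

(c) Let $\phi_i,\psi_i$ correspond to $f_i$ in \eqref{fi}, and let $Z=B^{1/(4m+4)}$. For $\zeta\in[-Z,Z]^{m+1}$ put
$$
q^\zeta=2T^{-1}\zeta_0b+4T^{-1/2}\sum_{i=1}^m(2Z-\zeta_i)^{1/2}\phi_i\cos(10^iB^2\psi_i).
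$$

For small $\kappa$ all these metrics are admissible. The symbol $\E$ denotes the mean over $\vartheta$, $\theta$ and a uniformly distributed $\tau\in[T,2T]$, with all coordinates independent. We identify geodesics of $g$ and $g'$ which have the same ends and homotopy class. They are $O(\eta^l)$-close, and a change of $\theta$ or $\zeta$ moves them by $O(T^{-1/4})$. From now on $\ell$ and $J$ refer to $g'$.

\subsection{A sum over geodesics}
We use the geometric optics construction on the universal cover, as in \cite{Be}. Let $r$ be the $g'$-distance from a point $y$, and let $r_0>0$ be small. For $r\geq r_0$ put $\mathcal L=J^{1/2}\Delta_{g'}J^{-1/2}-n^2/4$ and
$$
u_y=e^{i\lambda r}J^{-1/2}\sum_{j\leq M}\lambda^{-j}a_j,\qquad a_0=1,\quad2i\partial_ra_{j+1}=\mathcal La_j,\quad a_{j+1}|_{r=r_0}=0 .
$$
Then $(\Delta_{g'}-n^2/4-\lambda^2)u_y=\lambda^{-M}e^{i\lambda r}J^{-1/2}\mathcal La_M$.

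Let $\partial^j$, $j\geq1$, denote derivatives with respect to the two ends and to the coefficients with which the functions in (b) and (c) enter the metric. Then
\begin{equation}\label{derivs}
|\partial^jr|+|\partial^j\log J|\leq C_jr^{C_j}B^{Cj},\qquad|\partial^{j-1}a_i|\leq C_{ij}r^{C_{ij}}B^{C(i+j)} .
\end{equation}
Indeed, $S=\nabla^2r\geq0$ satisfies the Riccati equation. On differentiating $j$ times we obtain a linear equation for $\nabla^jS$ along rays. Its homogeneous part is the action of $-S$ on the indices, and its source is a polynomial in lower derivatives and in derivatives of the curvature. Since $S\geq0$, integration costs only a power of $r$. The same induction applies to any function with a known radial derivative. This covers $\log J$, the $a_i$, and the derivatives of $r$ in $y$ and in the coefficients, which satisfy the differentiated eikonal equation.

Let $\omega_0(r)$ vanish for $r\leq r_0$ and equal $1$ for $r\geq2r_0$. Define $\cJ(\lambda):L^2(\Sigma_0)\to L^2(Y)$ by the kernel $[\Delta_{g'},\omega_0]u_y$. If $\Im\lambda=y_0$ is a large constant, the sum of $\omega_0u_y$ over the deck group converges absolutely. By the resolvent bound and elliptic regularity, it equals the kernel of $R_{g'}(\lambda)\cJ(\lambda)$ up to an arbitrarily high power of $1/T$, if $M$ is large. Define $\cK_\zeta:L^2(\Sigma_0)\to L^2(\Sigma_k)$ by
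$$
\cK_\zeta=\Bigl(\frac{\eps t}\pi\Bigr)^{1/2}\int_{iy_0-R}^{iy_0+R}e^{-itw-\eps tw^2}\,R_{g'}(\tau+w)\cJ(\tau+w)\big|_{\Sigma_k}\,dw ,
$$
where $R$ is large depending on $\eps$. We estimate this operator in two ways.

On the subspace given by Theorem~\ref{lowrank}, we move the contour to $\Im w=-\sigma'$; the vertical sides are negligible. Elliptic regularity turns the $L^2(Y)$ bound into a uniform bound on $\Sigma_k$, and hence into a Hilbert--Schmidt bound. Thus
\begin{equation}\label{split}
\begin{gathered}
\cK_\zeta=\cK_\zeta'+\cK_\zeta'',\qquad\rank\cK'_\zeta\leq(1+\mathsf n(\tau))\log^4T,\\
\|\cK''_\zeta\|_2\leq T^{C_0+C}e^{-(\sigma'-C\eps)t}.
\end{gathered}
\end{equation}

Alternatively, we insert the sum over the deck group. The terms with $r>2t$ contribute $O(e^{-\sigma t})$ if $y_0$ is large. In the other terms we expand $(\tau+w)^{-j}$ in $w$ and evaluate the Gaussian integrals. The terms with $r<t/2$ then contribute $O(e^{Ct-t/(16\eps)})$. Therefore
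\begin{equation}\label{sum}
\cK_\zeta(x,y)=\sum_ce^{i\tau\ell(c)}J(c)^{-1/2}e^{-(\ell(c)-t)^2/(4\eps t)}a(c)+O(e^{-\sigma t}).
\end{equation}
The sum is over the geodesics from $y$ to $x$ with $g$-length in $[t/2,2t]$, and $a(c)=1+O(T^{-1/2})$. The number of terms is bounded by a power of $T$.

\subsection{Selecting the horseshoe}

\begin{lemma}\label{filter}
There is a linear combination of at most $B^{1/2}$ operators $\cK_\zeta$, with coefficients depending only on $\tau$ and bounded by $1$, whose kernel is
$$
\cK(x,y)=\sum_ce^{i\tau\ell(c)}A_c
$$
up to $O(Be^{-\sigma t})$. Here $\ell(c)$ is taken at $\zeta=0$, and $\sum_c|A_c|^2\leq e^{(-\gamma+C\eps)t}$. For test geodesics, $A_c$ is $1+o(1)$ times a positive number of size $e^{(-\chi/2+O(\eps))t}$.
\end{lemma}

\begin{proof}
1. Suppose first that $\int_cb\leq3$. Then $\dot\psi_i$ stays away from zero on each passage of $c$ through $U$. The length in the metric perturbed by a further factor $1+q$ is, up to third order in $q$,
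$$
\ell+\tfrac12\int_cq-\tfrac18\int_cq^2-\tfrac18\langle\nabla^\perp q,I^{-1}\nabla^\perp q\rangle .
$$
Here $I$ is the Jacobi operator with Dirichlet conditions. It is uniformly coercive on $H^1_0$, because the curvature is negative.

Take $q_i=\phi_i\cos(k_i\psi_i)$ with $k_i=10^iB^2$. The metric without $q^\zeta$ varies on scales at least $1/B$, so integration by parts gives $\int_cq_i=O(T^{-\infty})$. Moreover, $I^{-1}\nabla^\perp q_i$ equals $(k_i\dot\psi_i)^{-2}\nabla^\perp q_i$ up to $O(t^{1/2}/B)$ in $H^1$. Products of different frequencies are again non-stationary. So the quadratic term for $q=\sum\alpha_iq_i$ is
$$
-\frac1{16}\sum_i\alpha_i^2\int_c\phi_i^2\Bigl(1+\frac{|\nabla^\perp\psi_i|^2}{\dot\psi_i^2}\Bigr)+O(|\alpha|^2t/B).
$$
The integrand is $f_i+o(1)$. Passing from a multiplicative to an additive perturbation only multiplies $\phi_i$ by a slowly varying factor $1+o(1)$. Using \eqref{derivs} for the remainder, we obtain
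\begin{equation}\label{linear}
T(\ell|_\zeta-\ell|_{\zeta=0})=\zeta\cdot v+\rho(\zeta/Z),\qquad v=\Bigl(\int_cb+o(1),\ \int_cf+o(t)\Bigr),
\end{equation}
where $\rho(0)=0$ and $\rho$ is bounded in $C^\infty$. If $\int_cb>3$, the same argument gives \eqref{linear} in the variable $\zeta_0$ alone, for any fixed values of the others.

2. Let $\mathsf F$ be the indicator function of $[-2,2]\times t\cO'$, extended with period $2\pi t^2T/\tau$ in each variable. Its Fourier series is $\sum\mathsf f_\zeta e^{i\tau\zeta\cdot v/T}$, where $\zeta\in t^{-2}\Z^{m+1}$ and $|\mathsf f_\zeta|\leq1$. If $G$ lies in a bounded subset of $C_c^\infty$, then
$$
\sum_\zeta\mathsf f_\zeta e^{i\tau\zeta\cdot v/T}G(\zeta/Z)=\int\widehat G(\xi)\,\mathsf F\Bigl(v+\frac{T\xi}{\tau Z}\Bigr)\,d\xi ,
$$
where $\widehat G$ is normalised by $\int\widehat G=G(0)$. This expression is bounded. It equals $G(0)\mathsf F(v)+O(T^{-\infty})$ if $\mathsf F$ is constant within distance $1/2$ of $v$.

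Take the combination $\sum\mathsf f_\zeta\omega(\zeta/Z)\cK_\zeta$, where $\omega$ is a cut-off in the unit cube with $\omega(0)=1$. By \eqref{sum} and \eqref{linear}, the contribution of $c$ is negligible unless $\int_cb\leq3$ and $t^{-1}\int_cf\in\cO$. In that case it is $O(J^{-1/2})$. For a test geodesic it equals the term of \eqref{sum} at $\zeta=0$, up to a negligible error. Lemmas~\ref{horseshoe} and~\ref{select} complete the proof.
\end{proof}

\subsection{Random phases}
Fix $\tau$ and $\vartheta$, and put $I_\nu(c)=\int_cp_\nu/(1+q)$, computed for $g'=(1+q)g$ at $\theta=\zeta=0$. Consider two lists, each of at most two geodesics from $y$ to $x$ with lengths in $[1,2t]$. We call them \emph{related} if their sums of $I_\nu$ agree up to $B^{-n-2}$ for all $\nu$.

For unrelated lists, the difference of the total phases $\tau\sum\ell$ has a derivative of size at least $B/4$ in some $\theta_\nu$. By \eqref{derivs}, its higher derivatives and the logarithmic derivatives of the amplitudes in \eqref{sum} are bounded, for all values of $\zeta$. Therefore unrelated lists contribute $O(T^{-\infty})$ to all the moments considered below.

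\begin{lemma}\label{related}
If two lists are related, every tangent vector of one is within $B^{-1/5}$ of a tangent vector of the other, up to sign. Each list is related to at most $B^{o(1)}$ lists.
\end{lemma}

\begin{proof}
On summing over $\nu$, we see that all but a length $O(1/B)$ of one list lies within $1/B$ of the other. Take an arc of length $B^{-1/4}$ in the first list. Only $O(t)$ strands of the second pass near it. So one of them is within $1/B$ of two points of the arc which are at least $cB^{-1/4}/t$ apart. The directions then agree up to $O(tB^{-3/4})$, and the first claim follows.

Consequently each piece of length $cL$ of the first list stays close to a translate of one of the second list's geodesics, extended by $cL$. The corresponding element of $\pi_1(X)$ has $O(t^2)$ possible values, and there are $O(k)$ pieces.
\end{proof}

For the sums $S=\sum e^{i\tau\ell(c)}A_c$ which we consider, it follows that
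\begin{equation}\label{moments}
\E|S|^{2j}\leq B^{o(1)}\,\E\Bigl(\sum|A_c|^2\Bigr)^j+O(T^{-\infty}),\qquad j=1,2 .
\end{equation}

\subsection{The test operator}\label{sec.test}
Put $\zeta=0$. For $w\in\cW_j$, let $\ell_w(x,y)$ be the length of the geodesic from $y\in\Sigma_{j-1}$ to $x\in\Sigma_j$ which follows $w$. Let $\omega$ now be a cut-off in the unit ball of $\R^n$, with $0\leq\omega\leq1$ and $\omega=1$ near $0$. Define $\cU_j:L^2(\Sigma_{j-1})\to L^2(\Sigma_j)$ and $\cT_j$ by
$$
\cU_j(x,y)=\tau^{n/2}e^{-\chi L/2}\omega(x/\eta^2)\omega(y/\eta^2)\sum_{w\in\cW_j}e^{i\tau\ell_w(x,y)},\qquad\cT_j=\tau^{-n/2}\cU_j\cdots\cU_1 .
$$
By the avoidance property, the only kick on which $\cU_{j+1}$ depends is $\vartheta_j$.

For each string, the phase in the product is uniformly convex in the intermediate points. Indeed, spheres have positive curvature and the mixed derivatives are exponentially small. The critical point is the geodesic, and the intermediate cut-offs equal $1$ near it. Stationary phase and \eqref{derivs} give
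$$
\cT_j(x,y)=e^{i\pi n(j-1)/4}\omega(x/\eta^2)\omega(y/\eta^2)\sum_ce^{i\tau\ell(c)}A'_c .
$$
There is one term for each string in $\cW_1\times\dots\times\cW_j$, and $A'_c$ is $1+o(1)$ times a positive number comparable with $e^{-j\chi L/2}$. By \eqref{count} and \eqref{moments},
\begin{equation}\label{trace}
\E\|\cT_j\|_2^4\leq Be^{-2\gamma jL},\qquad\E\|\cK\|_2^2\leq Be^{-\gamma t}.
\end{equation}
In Section~\ref{sec.sch} we prove

\begin{theorem}\label{schatten}
One has $\E\|\cT_k\|_4^4\leq B^CT^{-d}e^{-2\gamma t}$.
\end{theorem}

\subsection{Proof of Theorem~\ref{dense}}
1. Call a test geodesic \emph{bad} if it has a $3B^{-1/5}$-encounter. Such an encounter cannot occur near its ends, in the sense of Lemma~\ref{encounter}. Otherwise we could follow the two strands until one of them ends, and find a second passage through $B(o_0,\eta)$ or $B(o_k,\eta)$. By that lemma, at most $B^{-c}e^{(h+C\eps)t}$ strings give bad geodesics.

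Let $c$ be a test geodesic which is not bad, and let $c'$ be related to it. Lift both from the same point. By Lemma~\ref{related}, each tangent vector of $c'$ is close to a translate $\alpha c$. The element $\alpha$ is unique, and so it is constant along $c'$. The avoidance property at $o_0$ gives $\alpha=1$, and that at $o_k$ shows that the two lifts end at the same point. Hence $c'=c$.

2. In $\E\Tr(\cK\cT_k^*)$, the test geodesics which are not bad therefore contribute only diagonal terms. These have asymptotically the same argument, and their total is at least $e^{(-\gamma-C\eps)t}$. By Lemmas~\ref{filter} and~\ref{related} and the Cauchy--Schwarz inequality, the bad ones contribute at most $B^{-c}e^{(-\gamma+C\eps)t}$. As $\eps k$ is small,
$$
|\E\Tr(\cK\cT_k^*)|\geq B^{-1}e^{-\gamma t}.
$$

3. Since $\sigma'>\gamma/2$ and $t=k\kappa\log T$, we can choose $k$ so large that \eqref{split} and Lemma~\ref{filter} give
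$$
\cK=\cK'+\cK'',\qquad\|\cK''\|_2\leq T^{-1}e^{-\gamma t/2},\qquad\E\rank\cK'\leq B(1+N/T).
$$
Here $N$ is the supremum of $N_{g''}(3T,\sigma)$ over all the metrics $g''$ involved. For the last inequality we integrated $\mathsf n(\tau)$ over $\tau$, using that neither $g'$ nor $g''$ depends on $\tau$. By H\"older's inequality,
$$
|\E\Tr(\cK'\cT_k^*)|\leq(\E\rank\cK')^{1/4}\,(\E\|\cK'\|_2^2)^{1/2}\,(\E\|\cT_k\|_4^4)^{1/4}.
$$
Step 2, \eqref{trace} and Theorem~\ref{schatten} now yield $\E\rank\cK'\geq B^{-C}T^d$. Thus $N\geq T^{1+d-C\kappa}$. Since $\kappa>0$ and $d<d(\mu)$ are arbitrary, the theorem follows.\qed

\section{Proof of Theorem~\ref{schatten}}\label{sec.sch}

Put $\rho_j=\cT_j\cT_j^*$. Then $\rho_{j+1}=\cU_{j+1}\rho_j\cU_{j+1}^*$ and $\|\cT_k\|_4^4=\|\rho_k\|_2^2$. We regard $\rho_j$ as a wave function of two points of phase space, and construct a weight which decays on average under the motion of such pairs. We fix $\tau$ and $\theta$, and write $\hbar=1/\tau$ and $p=n-d$.

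\subsection{The canonical map}
The function $\ell_w$ generates the symplectic map $(y,-\partial_y\ell_w)\mapsto(x,\partial_x\ell_w)$, and $|\det\partial_x\partial_y\ell_w|=e^{(-\chi+O(\eps))L}$. By Lemma~\ref{horseshoe}(i), the domains of these maps for different $w\in\cW_{j+1}$ are at least $B^{-C}$ apart, and so are their ranges. Together they form one map $F$. The derivatives of order $i$ of $F^{\pm1}$ are $O(B^{Ci})$.

It follows that $\cU_{j+1}^*\cU_{j+1}$ is, up to $O(T^{-\infty})$, a sum of $\hbar$-pseudodifferential operators with disjointly supported symbols of size $e^{C\eps L}$. Hence
\begin{equation}\label{norm}
\|\cU_{j+1}\|\leq e^{C\eps L}.
\end{equation}

Let $s=B^{-C_1}$, with $C_1$ large compared with the above constants. For $z\in\R^{2n}$ put
$$
\cV(z)=\min\bigl\{(|z|+\hbar)^{-n},\ s^{-d}(|z|+\hbar)^{-p}\bigr\}.
$$
The two expressions agree when $|z|+\hbar=s$. Let $\cV_F(P_1,P_2)=\cV(FP_1-FP_2)$ if both points lie in the domain of $F$, and let $\cV_F=0$ otherwise.

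\subsection{The motion of two points}

\begin{lemma}\label{twopoint}
If $P_1,P_2=O(\eta^2)$ and $z=P_1-P_2$ satisfies $|z|\geq\hbar$, then the mean of $\cV_F(P_1,P_2)$ over $\vartheta_j$ is at most $e^{(-2\gamma+C\eps)L}\cV(z)$.
\end{lemma}

\begin{proof}
1. Let $Q_1,Q_2$ be the images of $P_1,P_2$ on the section $x_0=3\eta$, just after the kick. Then $|Q_1-Q_2|\asymp|z|$. We claim that $(Q_1,(Q_1-Q_2)/|z|)$ has a density bounded by $\eta^{-C}$.

Rescale $B(o_j,9\eta)$ to unit size. The metric without the kick tends to the Euclidean metric in $C^5$, and both rays tend to the axis. After division by $\eta^{l+1}$, the response to $\vartheta_j$ is therefore $C^1$-close to a linear map. In this map the first ray feels the force $\frac12\nabla_{x'}V(x_0,0)$. The normalised difference of the rays is a non-zero affine function $\mathsf y(x_0)$, and it feels the force $\frac12\nabla^2_{x'}V(x_0,0)\mathsf y(x_0)$.

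The terms of $V$ which are linear in $x'$ produce every change of $Q_1$. The quadratic terms do not move $Q_1$, and they produce every change of the difference. If they did not, some non-zero affine $\mathsf y'$ would be orthogonal, with the cut-off as weight, to $\Theta\mathsf y$ for all symmetric matrices $\Theta(x_0)$ of degree two. The symmetric product of $\mathsf y$ and $\mathsf y'$ would then vanish identically, which is impossible. So the linear map is onto, uniformly by compactness, and the claim follows.

2. Let $|z|\leq s$. If both points are in the domain of $F$, they follow the same $w$, and $|FP_1-FP_2|\asymp|M(Q_1-Q_2)|$. Here $M$ is the linearised Poincar\'e map at $Q_1$. The admissible points $Q_1$ fill a volume at most $|\cW_{j+1}|e^{(-\chi+C\eps)L}\leq e^{(-\gamma+C\eps)L}$.

For $i=\lfloor p\rfloor<p$ one has the elementary bound \cite[Lemma~2.2]{Fa}
$$
\int_{|u|\leq C}|Mu|^{-p}\,du\leq\frac C{s_1(M)\cdots s_i(M)\,s_{i+1}(M)^{p-i}}.
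$$
By Lemma~\ref{horseshoe}(ii), the denominator is at least $e^{(\chi-\chi[d]-C\eps)L}$. Since $d<d(\mu)$, we have $\chi-\chi[d]\geq\gamma$. Together with step 1, this proves the lemma in this case.

3. Let $|z|>s$. The pair $(Q_1,Q_2)$ has density at most $\eta^{-C}|z|^{-2n}$. For given blocks $w_1,w_2$, use the initial and final positions $(y_i,x_i)$ as coordinates for $Q_i$. Each Jacobian is at most $e^{(-\chi+C\eps)L}$. Integration over $|y_1-y_2|\leq C|z|$ gives $C|z|^n$. Integration of $\cV_F\leq(|x_1-x_2|+\hbar)^{-n}$ gives $C\log T$. It remains to sum over $w_1$ and $w_2$.
\end{proof}

\subsection{Wave packets}
Take $\varphi\in C_c^\infty(\R^n)$ of norm one. For $P_i=(y_i,\xi_i)$ consider the kernel
$$
e_{P_1,P_2}(y,y')=\hbar^{-n/2}\varphi\Bigl(\frac{y-y_1}s\Bigr)\varphi\Bigl(\frac{y-y'-y_1+y_2}{\hbar/s}\Bigr)e^{i(\xi_1\cdot y-\xi_2\cdot y')/\hbar}.
$$
The map $\rho\mapsto\widehat\rho=\langle\rho,e_{P_1,P_2}\rangle$ is a windowed Fourier transform. It is an isometry from the Hilbert--Schmidt class to $L^2(d\mathsf m)$, where $d\mathsf m=(2\pi\hbar)^{-2n}dP_1dP_2$. Put
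$$
\mathcal N(\rho)=\int\cV(P_1-P_2)\,|\widehat\rho|^2\,d\mathsf m .
$$
The function $\widehat\rho_j$ is negligible and rapidly decreasing outside $|P_i|\leq C\eta^2$. In particular, $\|\rho_j\|_2^2\leq C\mathcal N(\rho_j)+O(T^{-\infty})$.

\begin{lemma}\label{packets}
Let $z=P_1-P_2$ and $|z|\geq\hbar s^{-3}$. Then $\langle\cU_{j+1}e_{P_1,P_2}\cU_{j+1}^*,e_{P_1',P_2'}\rangle$ is $O(T^{-\infty})$, with rapid decay in the momenta, unless $P_1,P_2$ lie in the domain of $F$ and $z'=P_1'-P_2'$ satisfies $|z'|\asymp|FP_1-FP_2|$.
\end{lemma}

\begin{proof}
Write $P_i'=(x_i,\xi_i')$. The term with blocks $w_1,w_2$ is an integral with phase $\hbar^{-1}$ times
$$
\ell_{w_1}(x,y)-\ell_{w_2}(x',y')+\xi_1\cdot y-\xi_2\cdot y'-\xi_1'\cdot x+\xi_2'\cdot x'.
$$
Use the variables $y$, $x$, $y-y'$, $x-x'$, rescaled by $s$, $s$, $\hbar/s$, $\hbar/s$. Put $P_i^0=(y_i,-\partial_y\ell_{w_i}(x_i,y_i))$, $z_0=P_1^0-P_2^0$ and $z_0'=FP_1^0-FP_2^0$.

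Integration by parts in the last two variables shows that the term is negligible unless $|P_2-P_2^0|+|P_2'-FP_2^0|\leq s^{1/2}$. Let $D=|y_1-y_2|+|x_1-x_2|$ if $w_1=w_2$, and $D=1$ otherwise. In the first two variables, the derivatives of the phase of order at least two are $O(\hbar^{-1}s^2B^C(D+\hbar/s))$. So the term is also negligible unless
$$
|z-z_0|+|z'-z_0'|\leq s^{1/2}D+\hbar s^{-2}.
$$
We have $D\leq B^C|z_0|$ and $B^{-C}\leq|z_0'|/|z_0|\leq B^C$. Hence $z$ and $z'$ equal $z_0$ and $z_0'$ up to relative errors $O(s^{1/3})$. Because of the cut-offs in $\cU_{j+1}$, the points $P_i^0$ are at distance at least $B^{-C}$ from the boundary of the domain of $F$. So the $P_i$ lie in this domain, and the bounds on $F$ give $|FP_1-FP_2|\asymp|z_0'|$.
\end{proof}

\subsection{The recursion}
The operator with kernel $e_{P_1,P_2}$ has norm $O(\hbar^{n/2}s^{-n})$. Since $\rho_j\geq0$, it follows that
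$$
\int_{|z|\leq\hbar s^{-3}}|\widehat\rho_j|^2\,d\mathsf m\leq B^C\hbar^n(\Tr\rho_j)^2+O(T^{-\infty}).
$$
As $\cV\leq s^{-d}\hbar^{-p}$, the part of $\rho_j$ synthesised from this region contributes at most $B^C\hbar^d(\Tr\rho_j)^2$ to $\mathcal N(\rho_{j+1})$.

For the remaining part we use Lemma~\ref{packets}. The output on a dyadic shell $|z'|\asymp r$ involves only the input with $|FP_1-FP_2|\asymp r$. Applying \eqref{norm} to each shell and summing, we obtain
$$
\mathcal N(\rho_{j+1})\leq e^{C\eps L}\int_{|z|\geq\hbar s^{-3}}\cV_F|\widehat\rho_j|^2\,d\mathsf m+B^C\hbar^d(\Tr\rho_j)^2+O(T^{-\infty}).
$$
The operator $\rho_j$ does not depend on $\vartheta_j$. So Lemma~\ref{twopoint} and \eqref{trace} give
$$
\E\mathcal N(\rho_{j+1})\leq e^{(-2\gamma+C\eps)L}\,\E\mathcal N(\rho_j)+B^CT^{-d}e^{-2\gamma jL}.
$$
Also $\mathcal N(\rho_1)\leq s^{-d}\hbar^{-p}\|\rho_1\|\Tr\rho_1\leq B^CT^{-d}$. The losses $B^C$ are added rather than multiplied, and $e^{C\eps t}\leq B$. Hence $\E\mathcal N(\rho_k)\leq B^CT^{-d}e^{-2\gamma t}$.\qed

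\section{Proof of Theorem~\ref{lowrank}}\label{sec.det}

In this section the exponents in $T^C$ depend only on $n$ and $l$. We write $E=\lambda^2+n^2/4$. Transposes refer to the bilinear pairing defined by $g'$. Fix $\tau'$ with $|\tau'-\tau|\leq R$, put $\lambda_0=\tau'+i$, and let $|\lambda-\lambda_0|\leq\sigma+2$.

\subsection{A determinant}
Let $W\in C_c^\infty(X;[0,1])$ equal $1$ near $\Omega$. We use the non-trapping estimate with an absorbing potential \cite{Va}, \cite[Section~4]{DV}. It says that for large $\tau'$ the inverse of $\Delta_g-E-i\tau'^2W$ continues holomorphically to our disc, and is bounded there, uniformly in $\tau'$, between compactly supported cut-offs. By ellipticity it is then $O(T^4)$ from $H^{-1}_{\rm comp}$ to $H^1_{\rm loc}$.

For $g'=e^{2u}g$ we have
$$
e^{(n+3)u/2}(\Delta_{g'}-E)e^{-(n-1)u/2}=(\Delta_g-E-i\tau'^2W)+V,
$$
where $V$ is a compactly supported function of size $O(T^2)$. Let $S$ be a symmetric, compactly supported mollifier at the scale $T^{-10}$. Then $V-SVS$ is $O(T^{-8})$ from $H^1$ to $H^{-1}$. Put $Q=e^{-(n+3)u/2}SVSe^{(n-1)u/2}$. This is a symmetric operator with a smooth, polynomially bounded kernel. By a Neumann series, $R^Q=(\Delta_{g'}-E-Q)^{-1}$ is holomorphic and $O(T^C)$ from $H^{-1}_{\rm comp}$ to $H^1_{\rm loc}$.

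The difference $G=R_{g'}-R^Q$ has a smooth symmetric kernel, and
\begin{equation}\label{G}
(\Delta_{g'}-E)G=-QR^Q,\qquad G=-R^QQR^Q+R^QQR_{g'}QR^Q .
\end{equation}

Let $A$ be a traceless symmetric endomorphism field supported in $\Omega$, with $\|A\|_\infty\leq T^{-C}$. If $A$ is real, the metric $g'(e^{-A}\cdot,\cdot)$ has the same volume form as $g'$, and its Laplacian is $\Delta_{g'}+\nabla^t(e^A-1)\nabla$. We use this formula for complex $A$ too, and denote the corresponding version of $R^Q$ by $R^Q_A$. Put
$$
D(\lambda,A)=\det(1+QR^Q_A),\qquad \mathsf d(\lambda,A)=D(\lambda,A)/D(\lambda,0).
$$
The function $D$ is holomorphic, and $\log|D|\leq T^C$. For real $A$ the resolvent equals $R^Q_A(1+QR_A^Q)^{-1}$, and by the Gohberg--Sigal theory \cite[Appendix~C]{DZ} the zeros of $D$ are the resonances, with their multiplicities. The resolvent identity gives
\begin{equation}\label{ratio}
\mathsf d=\det\bigl(1+(1+A'\nabla R^Q\nabla^t)^{-1}A'\,\nabla G\nabla^t\bigr),\qquad A'=e^A-1 .
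\end{equation}

At $\lambda_0$ the operator $(1+QR^Q)^{-1}=1-QR_{g'}$ is polynomially bounded. So $\log|D(\lambda_0,0)|\geq-T^C$, and $\bigl|\log|\mathsf d(\lambda_0,A)|\bigr|\leq1$ for $\|A\|_\infty\leq T^{-C}$. By Jensen's formula and the minimum modulus principle, every interval of length $1/T$ in $[1,1+\sigma]$ contains the radius of a circle about $\lambda_0$ on which $\log|D(\lambda,0)|\geq-T^C$. We call these circles \emph{good}. On a good circle, for every $m$,
\begin{equation}\label{apriori}
\prod_{j\leq m}s_j\bigl((1+QR^Q)^{-1}\bigr)\leq\frac{e^{\|QR^Q\|_1}}{|D(\lambda,0)|}\leq e^{T^C}.
\end{equation}

\subsection{The determinant detects large singular values}

\begin{lemma}\label{maxvol}
There is a family of at most $T^C$ real fields $A_\nu$, independent of $\tau'$ and $\lambda$, with $\|A_\nu\|_{C^l}\leq T^C$ and the following property. For each large $C_2$ there is $C_3$ such that, on good circles,
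$$
\mathsf S(\lambda):=\sum_j\log_+s_j\bigl(T^{-C_3}1_YR_{g'}(\lambda)1_Y\bigr)\leq1+\sup_{|w_\nu|\leq T^{-C_2}}\log\Bigl|\mathsf d\Bigl(\lambda,\sum w_\nu A_\nu\Bigr)\Bigr|,
$$
where the $w_\nu$ are complex.
\end{lemma}

\begin{proof}
1. Take finitely many smooth complex vector fields $v$ with $g(v,v)=0$ which span the complexified tangent space at each point of $\Omega$. For pairs $z=(x,v)$, $z'=(x',v')$ put $H(z,z')=a\,v_xv'_{x'}G(x,x')$. The number $a\in(0,T^{-C}]$ is chosen below. For a finite set $I$ of pairs, let $H_I$ be the corresponding symmetric matrix, with $\det H_\varnothing=1$. By \eqref{G} and \eqref{apriori},
$$
|\det H_I|\leq2^{-|I|}e^{T^C}.
$$

Let $M(r)$ be the supremum of $|\det H_I|$ over the sets $I$ lying over the $r$-neighbourhood $Y_r\Subset\operatorname{int}\Omega$ of $Y$. Since $1\leq M\leq e^{T^C}$, there is $r$ with $M(r+2r_1)\leq2M(r)$, where $r_1=T^{-C}$. Choose $I=\{z_1,\dots,z_m\}$ over $Y_r$ with $|\det H_I|\geq\max(1,M(r)/2)$. Then $m\leq T^C$, and no principal minor over $Y_{r+2r_1}$ exceeds $4|\det H_I|$ in modulus.

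2. Write $z_i=(x_i,v_i)$, and define $\psi_i$ and $\Psi$ by
\begin{equation}\label{cross}
\begin{gathered}
\psi_i(x)=a\sum_j(H_I^{-1})_{ij}\,(v_j)_{x'}G(x,x_j),\\
aG(x,x')=\sum_{i,j}\psi_i(x)(H_I)_{ij}\psi_j(x')+\Psi(x,x').
\end{gathered}
\end{equation}
Then $(v_j\psi_i)(x_j)=\delta_{ij}$. The function $H'=v_xv'_{x'}\Psi$ is the Schur complement of $H_I$, and it vanishes when an argument lies in $I$.

Removing one or two elements from $I$ shows that the principal minors of $H_I^{-1}$ of order at most two are bounded by $4$. By symmetry, the entries of $H_I^{-1}$ are then bounded by $5$. Adding one or two elements gives $|H'|\leq5$ in the same way. Replacing $z_i$ by $z$ multiplies the determinant by $(H_I^{-1})_{ii}H'(z,z)+(v\psi_i)(x)^2$, so $|v\psi_i|\leq5$.

By \eqref{G}, the functions $\psi_i$, and $\Psi$ in each variable, satisfy the Helmholtz equation up to smooth, polynomially bounded errors. We apply elliptic regularity to their differentials and then use the equation itself. This shows that $\psi_i$ and $\Psi$ are $O(T^C)$ in $C^{4n+10}$ over $Y_{r+r_1}$.

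3. Let $\mathsf w=T^C$ be large compared with $m^2$. Then let $\rho=T^{-C}$ be small compared with $1/\mathsf w$ and with the reciprocals of all the previous bounds. Take real bumps $\phi$ at the scale $\rho$, centred on a $\rho$-net, with $\int\phi^2=\rho^{n+1}$. The fields $A_\nu$ are the real and imaginary parts of $\phi^2vv^t$. They are traceless because $g(v,v)=0$. None of these choices depends on $a$.

Given $C_2$, put $a'=T^{-C_2-C}$ and $a=a'\rho^{n+1}/\mathsf w$. Let $\phi_i$ be a bump next to $x_i$, and take $A=a'\sum\phi_i^2v_iv_i^t$. Thus $A=a'\mathsf B^t\mathsf B$, where $\mathsf B$ sends a vector field $\xi$ to $(\phi_iv_i^t\xi)_{i\leq m}$. By \eqref{ratio},
$$
\mathsf d=\det\bigl(1+a'(1+O(a'T^C))\,\mathsf B\nabla G\nabla^t\mathsf B^t\bigr).
$$
By step 2,
$$
a'\mathsf B\nabla G\nabla^t\mathsf B^t=\mathsf w\,(\iota H_I\iota^t+\mathsf E).
$$
Here $\iota$ is within $\rho T^C$ of a real isometry defined on $\C^m$. Also $\|\mathsf E\|_1\leq\rho T^C$, because on the rescaled bumps $H'$ and its derivatives are $O(\rho T^C)$. As $\|H_I^{-1}\|\leq5m$, we conclude that $|\mathsf d|\geq\frac12\mathsf w^m|\det H_I|$.

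4. Finally, \eqref{cross} gives $s_j(a1_YR_{g'}1_Y)\leq T^C(1+s_j(H_I))$, where $s_j(H_I)=0$ for $j>m$. For $j\leq m$ we have $\mathsf ws_j(H_I)\geq1$. So $\mathsf S\leq\log(\mathsf w^m|\det H_I|)$ if $C_3$ is large.
\end{proof}

\subsection{From complex to real perturbations}
Let $N$ be the number of fields $A_\nu$, and put $\mathsf v(w)=\log|\mathsf d(\lambda,\sum w_\nu A_\nu)|$, with $\lambda$ on a good circle. Choose $b_0=T^{-C}$ so small that all the above applies for $|w_\nu|\leq b_0$, and that the real metrics are within $1/T$ of $g'$ in $C^l$. On this polydisc $\mathsf v$ is plurisubharmonic, $\mathsf v\leq\mathsf L=T^C$, and $\mathsf v(0)=0$.

Let $b_1\ll b_0$, and consider the disc $|w|<b_0$ slit along $[b_1,b_0)$. Seen from $0$, the slit has harmonic measure $1-O((b_1/b_0)^{1/2})$. Let $\pi$ be the normalised harmonic measure on the slit, and let $\bar{\mathsf v}$ be the mean of $\mathsf v$ for $\pi^{\otimes N}$. By Harnack's inequality in each variable, for $|w_\nu|\leq T^{-C_2}\ll b_1$,
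$$
\mathsf L-\mathsf v(w)\geq(1-\xi)(\mathsf L-\bar{\mathsf v}),\qquad\xi=CN\bigl((b_1/b_0)^{1/2}+T^{-C_2}/b_1\bigr).
$$
Choose $b_1=T^{-C}$ and $C_2$ so that $\xi\leq1/(2\mathsf L)$. Taking $w=0$ gives $\mathsf L-\bar{\mathsf v}\leq2\mathsf L$, and hence $\mathsf v(w)\leq\bar{\mathsf v}+1$. By Lemma~\ref{maxvol}, $\mathsf S(\lambda)\leq\bar{\mathsf v}+2$.

Let $g''$ equal $g'$ with probability $1/2$, and otherwise the metric given by a real $w$ with law $\pi^{\otimes N}$. This law does not depend on $\tau'$. All resonances are at distance at least $1$ from $\lambda_0$. So Jensen's formula for $\mathsf d$ shows that
\begin{equation}\label{mean}
\text{the mean of $\mathsf S$ over any good circle is at most }\bar{\mathsf S}=O(1+\mathsf n(\tau)).
\end{equation}

\subsection{Construction of the subspace}
Put $F(\lambda)=T^{-C_3-3}1_YR_{g'}(\lambda)\cJ(\lambda)$. At a resonance, the principal part of $F(\lambda)f$ in the variable $E$ is determined by its residue, through the equation, and the residue lies in the range of the residue of the resolvent. So $F$ is holomorphic in $|\lambda-\lambda_0|<1+\sigma$ on a subspace of codimension at most $2\mathsf n(\tau)$. By \eqref{apriori}, it is bounded there by $e^{T^C}$ inside any good circle.

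Suppose that $\|F\|\leq e^a$ on some subspace in the disc of radius $r$, where $a\geq\log T$. Let $r_2=(\log T)^{-2}$, and take a good circle with radius in $[r-2r_2,r-r_2]$. By \eqref{mean}, it contains $M=\lceil Ca/r_2\rceil$ equally spaced points $\lambda_i$ with $\sum\mathsf S(\lambda_i)\leq M\bar{\mathsf S}$. Let $F_i$ be the part of $F(\lambda_i)$ with singular values greater than $e$. Then
$$
\log\det\Bigl(1+\sum F_i^*F_i\Bigr)\leq\sum\log\det(1+F_i^*F_i)\leq3M\bar{\mathsf S}.
$$
So $\sum F_i^*F_i$ has $O(\bar{\mathsf S}/r_2)$ eigenvalues above $e^{a/2}$. On the orthogonal complement of their eigenvectors, $\|F(\lambda_i)\|\leq e^{a/4}+e$ for all $i$.

In the smaller disc, $F$ differs by at most $1$ from its Taylor polynomial of degree less than $M$. This polynomial is bounded by $M$ times its largest value at the points $\lambda_i$. Hence $\|F\|\leq e^{a/2}$ in the smaller disc, on the smaller subspace.

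After $O(\log T)$ such steps we have $\|F\|\leq T$ in a disc of radius $1+\sigma-o(1)$, on a subspace of codimension $O(\bar{\mathsf S}\log^3T)$. A bounded number of these discs, with different $\tau'$, cover the part of the rectangle where $\Im\lambda\leq1$. We intersect the corresponding subspaces. For $\Im\lambda\geq1$ the resolvent is bounded by the spectral theorem.\qed

\section{An example}\label{sec.ex}

\subsection{Definition of $g_a$}
Let $(M,g_M)$ be a closed hyperbolic surface, and let $X=\R\times M$ with the hyperbolic metric $g_0=dr^2+\cosh^2r\,g_M$. For $0<a<1$ take a smooth even function $f$ with $f(0)=1$, $f''(0)=a^2$, $f''>0$, and $f(r)=\cosh r$ outside a small interval. The metric $g_a=dr^2+f(r)^2g_M$ has sectional curvatures between $-f''/f$ and $-(1+f'^2)/f^2$, so it lies in $\cG$.

Its trapped set is the unit tangent bundle of $\{r=0\}$. Thus $\dim K=3$, and \eqref{upper} gives $\nu_{g_a}(\sigma)\leq2$ for all $\sigma$.

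\subsection{Nearby metrics}
The Liouville measure $\mu$ on $K$ has entropy $1$ and exponents $a$ and $1$. Hence
$$
d(\mu)=2-a,\qquad\gamma(\mu)=a .
$$
So $g_a$ violates the conclusions of Theorems~\ref{th1} and~\ref{th2}, and the genericity assumption cannot be removed. All the branching of trajectories takes place in the strongly expanded direction, and the weakly expanded direction is unused.

The horseshoe of Lemma~\ref{horseshoe} persists under small changes of the metric, with almost the same entropy and exponents. Given $\eps>0$, Theorems~\ref{th1} and~\ref{th2} therefore show that generic metrics sufficiently close to $g_a$ satisfy
$$
\nu_g(a/2+\eps)\geq3-a-\eps,\qquad\dim K\geq5-2a-2\eps .
$$
For small $a$, an arbitrarily small perturbation thus raises the exponent from at most $2$ to nearly the value $3$ of Weyl's law for a closed three-manifold.

\end{document}
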